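\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sG}{\mathsf G}
\newcommand{\sW}{\mathsf W}
\newcommand{\bchi}{\bar\chi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\TAP}{TAP}

\title{The exact cost of chaos in the SK model\\ at nearby temperatures and fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the free energy needed to hold two copies of the Sherrington--Kirkpatrick model, at nearby temperatures and magnetic fields, at a prescribed overlap. Everywhere below the de Almeida--Thouless line, and for every overlap in the interior of the support of the Parisi measure, this cost is asymptotic to a quadratic form in the differences of temperature and field. We give the form in terms of the Parisi solution of one copy, and prove that it is positive definite and strictly increasing in the overlap. For two small fields at the same temperature, the cost of overlap $u$ is asymptotic to $\frac14(h_1-h_2)^2\int_0^u x(q)\,dq$, where $x$ is the Parisi distribution function. The proof uses neither the replica trick nor an expansion around the critical point.
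\end{abstract}

\section{Introduction}

A mean field spin glass is called chaotic if a small change of temperature or field replaces its equilibrium states by unrelated ones. Following Kondor and V\'egs\H{o} \cite{K,KV}, Franz and Ney-Nifle \cite{FN} studied this effect in the Sherrington--Kirkpatrick (SK) model. They measured it by the free energy excess $\Delta F$ of two copies, with different parameters, whose overlap is held at a value $u$. For equal parameters $\Delta F$ vanishes when $u$ lies in the support of the Parisi measure. Working with replicas near the critical point, they found that the ultrametric saddle point responsible for this disappears when the parameters differ. They inferred that $\Delta F>0$ and estimated it with trial functions.

Later replica work showed that the question is delicate. At zero field Rizzo \cite{R} found other saddle points which have no cost in low orders of perturbation theory. Rizzo and Crisanti \cite{RC} had to go to ninth order to find a cost, which they estimated to be proportional to $u^7(T_1-T_2)^2$ near the critical point; see also \cite{PR}.

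Rigorous results on chaos were obtained by Chen and Panchenko \cite{CP} and Chen \cite{C} under conditions on the interactions or on random fields, and by Panchenko \cite{P16} for generic even mixtures. For the SK model itself, Aronow and Lopatto \cite{AL} have recently proved that at zero field the overlap between two different temperatures tends to zero. Their theorem is a statement of convergence and does not give the free energy cost. To our knowledge the size of $\Delta F$ has not been determined rigorously in the regime considered here.

In this paper we determine $\Delta F$ to leading order in the difference of the parameters, with the exact coefficient. The result holds in the whole glass phase, with or without a field, and for any simultaneous change of temperature and field. The overlap may be any interior point of the support, which is the range treated in the main argument of \cite{FN}. The coefficient is the difference between the susceptibility of the whole system and that of one cluster of states, and we prove that it never vanishes.

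We bound the constrained free energy from above by the Guerra--Talagrand interpolation. We bound it from below by constructing a pair of generalized TAP states \cite{CPS} with message passing, in the manner of \cite{Su,Mo,Se}. These tools are known. What is new is that the two bounds can be made to agree to second order, and that the resulting form is strictly positive. We rely on Lopatto's description of the Parisi measure \cite{L0,Lh}.

Section 2 contains the definitions and the facts about one copy that we need. In section 3 we define the susceptibility of a cluster and compute its magnetic part at zero field. Section 4 states the theorem and derives it from the two bounds. Section 5 contains the conclusions. The bounds are proved in the appendix.

\section{The model}

For $\sigma\in\{-1,1\}^N$ let $H(\sigma)=(2N)^{-1/2}\sum_{i,j}g_{ij}\sigma_i\sigma_j$, with independent standard Gaussian $g_{ij}$. For $\theta=(\beta,h)$ put $T=1/\beta$ and
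\[
\cZ(\theta)=\sum_\sigma e^{\beta H(\sigma)+h\sum_i\sigma_i},\qquad F(\theta)=\lim_{N\to\infty}\frac1N\E\log\cZ(\theta).
\]
Define $F(\theta_1,\theta_2;u)$ in the same way from the product $\cZ(\theta_1)\cZ(\theta_2)$, keeping only the pairs with $\sigma^1\cdot\sigma^2/N=u_N$, where $u_N\to u$. The limit exists \cite{P18}. It is continuous in $u$, and the constraint can be replaced by a shrinking window, because flipping a small fraction of the spins changes the energy and entropy per spin by little. The free energy excess is
\begin{equation}
\Delta F(\theta_1,\theta_2;u)=F(\theta_1)+F(\theta_2)-F(\theta_1,\theta_2;u)\ge0 .
\end{equation}
By Gaussian concentration, independent samples from the two Gibbs measures have overlap $u_N$ with probability $e^{-N\Delta F+o(N)}$, for almost every realization of the couplings.

\paragraph{The Parisi solution.}
We measure overlaps $q$ by the time $t=\beta^2q$. Let $\mu$ be the Parisi measure in this variable, $m(t)=\mu[0,t]$, and $x(q)=m(\beta^2q)$. The Parisi formula \cite{G,T06} reads
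\begin{equation}\label{parisi}
F(\theta)=\Phi(0,h)-\frac{T^2}2\int_0^{\beta^2}t\,m\,dt,\qquad
\Phi_t+\tfrac12(\Phi_{xx}+m\Phi_x^2)=0,\quad \Phi(\beta^2,x)=\log2\cosh x .
\end{equation}
The minimizing measure $\mu$ is unique \cite{AC1}, and hence weakly continuous in $\theta$. The \emph{glass phase} is the open set of $\theta$ for which $\mu$ is not a point mass. It is the region below the de Almeida--Thouless line \cite{To,LAT}.

In the glass phase the support of $\mu$ is an interval $I=[t_0,t_1]=[\beta^2q_0,\beta^2q_1]$ with $q_1<1$. For $h=0$ this is proved in \cite{L0}, and $t_0=0$. For $h\ne0$ it is \cite[Theorem 1.1]{Lh}, which also gives $t_0>0$ and an atom at $t_1$. From now on $\theta$ is in the glass phase.

Let $B$ be a Brownian motion and $dX_t=m(t)\Phi_x(t,X_t)\,dt+dB_t$, $X_0=h$. Write $\alpha_t,\chi_t,\zeta_t$ for $\Phi_x,\Phi_{xx},\Phi_{xxx}$ at $(t,X_t)$, and put
\[
\alpha_*=\alpha_{t_1}=\tanh X_{t_1},\qquad \chi_*=\chi_{t_1}=1-\alpha_*^2,\qquad \bchi(t)=\E\chi_t .
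\]
The spatial derivatives of $\Phi$ are bounded, $|\alpha_t|<1$ and $0<\chi_t\le1$. It\^o's formula and the optimality of $\mu$ give \cite{AC1,AC2}
\begin{gather}
d\alpha_t=\chi_t\,dB_t,\qquad d\chi_t=-m\chi_t^2\,dt+\zeta_t\,dB_t,\label{ito}\\
\E\alpha_t^2=T^2t,\quad \E\chi_t^2=T^2\quad(t\in I),\qquad
\bchi(t)=1-q_1+T^2\int_t^{t_1}m\quad(t\le t_1).\label{marg}
\end{gather}
For $t\in I$ let $\cF_t=\sigma(B_s:t_0\le s\le t)$. For $\tau\in I$ put $\Lambda_\tau=\chi_*\exp\int_\tau^{t_1}m\chi_t\,dt$. By (\ref{ito}), $\E[\Lambda_\tau|\cF_\tau]=\chi_\tau$. The drift of $X$ is bounded and $\chi_*=\sech^2X_{t_1}$, so this formula and its derivative in $X_\tau$ give
\begin{equation}\label{tails}
C^{-1}e^{-2|X_\tau|}\le\chi_\tau\le Ce^{-2|X_\tau|},\qquad |\zeta_\tau|\le C\chi_\tau,\qquad \E[\Lambda_\tau^2|\cF_\tau]\le C\chi_\tau^2 .
\end{equation}

By Girsanov's theorem and (\ref{parisi}), the law of $X$ on $[0,\tau]$ has density
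\begin{equation}\label{dens}
\exp\Big(m(\tau)\Phi(\tau,X_\tau)-\int_{[0,\tau]}\Phi(t,X_t)\,d\mu\Big)
\end{equation}
with respect to Brownian motion started at $h$. Let $\eta\in H^1[0,\tau]$ with $\eta(0)=0$, and let $\partial_\eta$ be the derivative of a functional of the path along $X\mapsto X+s\eta$. Gaussian integration by parts in (\ref{dens}) gives
\begin{equation}\label{ibp}
\E[U\Theta_\eta]=\E[\partial_\eta U],\qquad
\Theta_\eta=\int_0^\tau\eta'\,dX+\int_{[0,\tau]}\big(\eta(t)\alpha_t-\eta(\tau)\alpha_\tau\big)\,d\mu .
\end{equation}
If $\eta(\tau)=0$, then $\partial_\eta$ treats every function of $X_\tau$ as a constant.

\section{The susceptibility of a cluster of states}

The following picture guides the definitions; it is not used in the proofs. Two copies at overlap $u$ lie in a common cluster of states, at level $\tau=\beta^2u$ of the Parisi tree. Give them the parameters $\theta\pm\delta d$. Free copies can move to different clusters, whereas constrained copies must deform the same one. The first order responses cancel, so $\Delta F/\delta^2$ should be the difference of two susceptibilities. We now define these susceptibilities.

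Let $\cH$ be the Hilbert space of $\cF_{t_1}$-measurable $D$ with $\E[D^2/\chi_*]<\infty$. One should think of $D$ as a variation of the local magnetization $\alpha_*$. Write $D_t=\E[D|\cF_t]$ and $dD_t=w_t\,dB_t$ for $t\in I$. Fix a direction $d=(\dot\beta,\dot h)$ and put $\kappa=\dot\beta/\beta$. For $t_0\le\tau<t_1$ define
\begin{gather*}
\cQ_\tau(D)=\E\frac{D^2}{\chi_*}-\int_\tau^{t_1}m\,\E D_t^2\,dt,\qquad
z_D(t)=\beta^2\E[\alpha_tD]+\kappa t,\qquad
\lambda(t)=1-\beta^2\E[\chi_t\chi_\tau],\\
C_\tau=\kappa^2\Big(\frac{\beta^2}2+\frac{3T^2}2\int t^2\,d\mu+T^2\int_0^\tau t\,m\,dt\Big).
\end{gather*}
For $t_0\le t\le\tau$, equations (\ref{ito}) and (\ref{marg}) give $\lambda(t)=\beta^2\int_t^\tau m(s)\E[\chi_t\chi_s^2]\,ds$. Since $m$ is nondecreasing and positive on $(t_0,\tau]$, it follows that $\lambda(t)\ge c(\tau-t)$ with $c>0$. By It\^o's formula $\lambda$ is Lipschitz.

The \emph{susceptibility at level $\tau$} is
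\begin{equation}\label{K}
\begin{gathered}
K_\tau(d)=C_\tau-\min\big\{\cE(D):\ D\in\cH,\ z_D=0\text{ on }[\tau,t_1]\big\},\\
\cE(D)=\cQ_\tau(D)-2\dot h\,\E D+T^2\int_{[t_0,\tau)}\frac{z_D^2}{\lambda}\,d\mu .
\end{gathered}
\end{equation}
We show in section 4 that the minimum is attained. The minimizer is unique by the next lemma, and is linear in $d$, so $K_\tau$ is a quadratic form on $\mathbb R^2$.

Let $\cA_\tau$ be the closed linear span in $L^2$ of $\{\alpha_t:\tau\le t\le t_1\}$. Its elements are $n_0\alpha_\tau+\int_\tau^{t_1}n\,d\alpha$, with a constant $n_0$ and a deterministic $n\in L^2$.

\begin{lemma}\label{form}
The form $\cQ_\tau$ is equivalent to the squared norm of $\cH$. For $V\in L^2(\cF_{t_1})$ define $\sG V\in\cH$ by $\cQ_\tau(\sG V,D)=\E[VD]$ for all $D\in\cH$, and put $\cQ^*_\tau(V)=\E[V\sG V]$. Then:

(a) If $\xi$ is $\cF_\tau$-measurable, $\sG\xi=\xi\Lambda_\tau$. In general $(\sG V)_\tau=\E[\Lambda_\tau V|\cF_\tau]$.

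(b) If $V\in\cA_\tau$, then $(\sG V)_\tau$ is a function of $X_\tau$, bounded by a constant times $\chi_\tau$.

(c) The spaces $\sG\cA_\tau$ and $\sG\cA_{t_0}$ are closed in $\cH$.
\end{lemma}

\begin{proof}
By (\ref{ito}), the drift of $D_t^2/\chi_t$ is $mD_t^2+(w_t-D_t\zeta_t/\chi_t)^2/\chi_t$. By Cauchy--Schwarz, $D_t^2/\chi_t\le\E[D^2/\chi_*|\cF_t]$, which justifies taking expectations. Hence
\begin{equation}\label{square}
\cQ_\tau(D)=\E\frac{D_\tau^2}{\chi_\tau}+\int_\tau^{t_1}\E\frac{(w_t-D_t\zeta_t/\chi_t)^2}{\chi_t}\,dt .
\end{equation}
Stopping at $t$ instead gives $\E[D_t^2/\chi_t]\le\cQ_\tau(D)+\int_\tau^t\E[D_s^2/\chi_s]\,ds$, and Gronwall's lemma proves the equivalence.

For $D=\xi\Lambda_\tau$ we have $w_t=D_t\zeta_t/\chi_t$. Polarizing (\ref{square}) gives the first part of (a), and the symmetry of $\sG$ gives the second. Part (b) follows from (a), the Markov property and (\ref{tails}). On $\cA_{t_0}$ the Burkholder inequality gives $\|V\|_4\le C\|V\|_2$, so $\cQ_\tau(V)\le C\,\E V^2$. Therefore $\cQ_\tau^*(V)\ge(\E V^2)^2/\cQ_\tau(V)\ge c\,\E V^2$, which proves (c).
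\end{proof}

\paragraph{Zero field.}
When $h=0$, split $D$ into its even and odd parts under $B\mapsto-B$. The two parts are orthogonal for $\cQ_\tau$. Only the odd part enters $z_D$, and only the even part enters $\E D$. By Lemma \ref{form}(a) the best even part is $\dot h\Lambda_\tau$, and it contributes $\dot h^2\bchi(\tau)$ to $K_\tau$. The odd part contributes a multiple of $\dot\beta^2$. By (\ref{marg}), for $\tau=\beta^2u$,
\begin{equation}\label{zero}
K_0(d)-K_\tau(d)=A(\beta,u)\,\dot\beta^2+\dot h^2\int_0^ux(q)\,dq ,
\end{equation}
where $A(\beta,u)$ is given by (\ref{K}) with $d=(1,0)$. The positivity of the second coefficient is plain. The positivity of $A$, and of the whole form when $h\ne0$, is part of the theorem below.

\section{Chaos in the SK model}

\begin{theorem}
Let $\theta$ be in the glass phase and $q_0<u<q_1$. Put $g_u=K_{t_0}-K_{\beta^2u}$.

(i) As $\theta_1,\theta_2\to\theta$,
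\[
\Delta F(\theta_1,\theta_2;u)=\tfrac14\,g_u(\theta_1-\theta_2)+o(|\theta_1-\theta_2|^2).
\]

(ii) The form $g_u$ is positive definite, and so is $g_{u'}-g_u$ for $u<u'<q_1$.
\end{theorem}

In particular, by (\ref{zero}), for every $\beta>1$ and $0<u<q_1$,
\begin{equation}\label{field}
\Delta F\big((\beta,h_1),(\beta,h_2);u\big)\sim\frac{(h_1-h_2)^2}4\int_0^ux(q)\,dq\qquad(h_1,h_2\to0).
\end{equation}

\paragraph{The two bounds.}
For $t_0<\tau<t_1$ let
\[
\Sigma_\tau(\delta)=\delta^{-2}\big[F(\theta+\delta d,\theta-\delta d;T^2\tau)-2F(\theta)\big].
\]
For $\tau=t_0$ define $\Sigma_{t_0}$ in the same way with the unconstrained sum $F(\theta+\delta d)+F(\theta-\delta d)$.

Let $H_\tau$ be the space of $\eta\in H^1[0,\tau]$ which are linear on $[0,t_0]$ and vanish at $0$ and $\tau$. Thus $H_{t_0}=\{0\}$. For $\eta\in H_\tau$ and $V\in\cA_\tau$ put
\begin{equation}\label{S}
\begin{split}
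S_\tau(\eta,V)={}&C_\tau+\cQ^*_\tau\Big(\dot h+\int_0^\tau\eta'\,dX+V\Big)+2\kappa\E[\alpha_*V]\\
&-\bchi(\tau)\int_0^\tau\eta'^2\,dt+T^2\int_{[0,\tau]}(\eta^2-2\kappa t\eta)\,d\mu .
\end{split}
\end{equation}
For $D\in\cH$ and $t\in I$ put $a(t)=\E[\alpha_tD]$ and $e(t)=\E[B_tD]$. Extend $a$, $e$ and $z_D$ linearly to $[0,t_0]$, with value $0$ at the origin. On $I$ we have $a'=\E[\chi_tw_t]$ and $e'=\E w_t$, so $a,e\in H^1$ depend continuously on $D$. Put
\begin{equation}\label{J}
\begin{split}
J_\tau(D)={}&-\cQ_\tau(D)+2\dot h\,\E D+\frac{\beta^2}2\big(\kappa\bchi(t_1)-2a(t_1)\big)^2\\
&+\int_0^{t_1}\big[2(\beta^2a'+\kappa)e'-\beta^4\bchi(t\vee\tau)a'^2+2\kappa ma\big]\,dt .
\end{split}
\end{equation}

\begin{proposition}\label{bounds}
For $t_0\le\tau<t_1$ and all $D\in\cH$, $\eta\in H_\tau$, $V\in\cA_\tau$,
\[
J_\tau(D)\le\liminf_{\delta\to0}\Sigma_\tau(\delta)\le\limsup_{\delta\to0}\Sigma_\tau(\delta)\le S_\tau(\eta,V).
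\]
The same holds if, in the definition of $\Sigma$, the parameters $(\theta,\tau,d)$ are replaced by parameters which converge to them as $\delta\to0$.
\end{proposition}

The proof is in the appendix. We show next that there is no gap between the bounds.

\begin{proposition}\label{nogap}
There are $D_\eps\in\cH$, $\eta_\eps\in H_\tau$ and $V_\eps\in\cA_\tau$ such that $J_\tau(D_\eps)$ and $S_\tau(\eta_\eps,V_\eps)$ both tend to $K_\tau(d)$ as $\eps\downarrow0$.
\end{proposition}

\begin{proof}
Integrals in $\mu$ are over $[t_0,\tau)$. The zero of $\lambda$ at $\tau$, which expresses the marginal stability of the Parisi solution, requires a regularization.

\emph{Step 1: the regularized minimizer.} Let $\cE_\eps$ be $\cE$ with $\lambda+\eps$ in place of $\lambda$. By Lemma \ref{form} it has a unique minimizer $\tilde D_\eps$ under the constraint in (\ref{K}). Call the minimum $e_\eps$. It increases as $\eps\downarrow0$, and it is bounded because $z_D\equiv0$ for $D=-\kappa\alpha_*$. For $\eps'<\eps$,
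\[
\cQ_\tau(\tilde D_{\eps'}-\tilde D_\eps)\le\cE_\eps(\tilde D_{\eps'})-e_\eps\le e_{\eps'}-e_\eps .
\]
So $\tilde D_\eps$ converges in $\cH$ to some $\tilde D$. By Fatou's lemma $\tilde D$ minimizes $\cE$, and $e_\eps\to\cE(\tilde D)$.

Let $\tilde z_\eps=z_{\tilde D_\eps}$. Define $\eta=\eta_\eps\in H_\tau$ by $\eta=\tilde z_\eps/(\lambda+\eps)$ on $[t_0,\tau]$, and put $Y=\int\eta(t)\alpha_t\,d\mu$. The Euler--Lagrange equation says that $\cQ_\tau(\tilde D_\eps,D')=\E[(\dot h-Y)D']$ whenever $D'\perp\cA_\tau$ in $L^2$. By Lemma \ref{form}(c) there is $V=V_\eps\in\cA_\tau$ with
\begin{equation}\label{EL}
\tilde D_\eps=\sG(\dot h-Y+V).
\end{equation}
We claim that
\begin{equation}\label{small}
\eps\int\eta_\eps^2\,d\mu\to0,\qquad \eps^2\int_0^\tau\eta_\eps'^2\,dt\to0 .
\end{equation}
The first limit follows from $e_\eps-e_{2\eps}\ge\cE_\eps(\tilde D_\eps)-\cE_{2\eps}(\tilde D_\eps)\ge\frac12T^2\eps\int\eta_\eps^2\,d\mu$. For the second, on $[t_0,\tau)$,
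\[
|\eps\eta_\eps'|\le\frac{\eps}{\lambda+\eps}\Big(|\tilde z_\eps'|+\frac{C|\tilde z_\eps|}{\tau-t}\Big).
\]
The functions $\tilde z_\eps$ converge in $H^1$ and vanish at $\tau$, so by Hardy's inequality the bracket converges in $L^2$. The prefactor is at most $1$ and tends to $0$ pointwise. On $[0,t_0]$ the slope of $\eta_\eps$ stays bounded. This proves (\ref{small}).

\emph{Step 2: the value of $S_\tau$.} Here $\Theta=\Theta_\eta=\int_0^\tau\eta'\,dX+Y$. Put
\begin{equation}\label{De}
D=D_\eps=\sG\Big(\dot h+\int_0^\tau\eta'\,dX+V\Big)=\tilde D_\eps+\Theta\Lambda_\tau .
\end{equation}
By Lemma \ref{form}, $(\tilde D_\eps)_\tau$ is $-\chi_\tau Y$ plus a function of $X_\tau$. With $\ell=T^2\int(1-\lambda)\eta^2\,d\mu$, formula (\ref{ibp}) therefore gives
\[
\E[\tilde D_\eps\Theta]=-\ell,\qquad \E[\chi_\tau\Theta^2]=\bchi(\tau)\int_0^\tau\eta'^2\,dt+\ell .
\]
Inserting these in (\ref{S}), we find
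\[
S_\tau(\eta,V)=C_\tau+\cQ_\tau^*(\dot h-Y+V)+2\kappa\E[\alpha_*(V-Y)]+T^2\int\lambda\eta^2\,d\mu .
\]
By (\ref{EL}) the second term is $2\E[\tilde D_\eps(\dot h-Y+V)]-\cQ_\tau(\tilde D_\eps)$. The variable $\tilde D_\eps+\kappa\alpha_*$ is orthogonal to $V$, and its inner product with $Y$ is $T^2\int(\lambda+\eps)\eta^2\,d\mu$. Hence
\[
S_\tau(\eta,V)=C_\tau-e_\eps-\eps T^2\int\eta^2\,d\mu\ \longrightarrow\ K_\tau(d).
\]

\emph{Step 3: the value of $J_\tau$.} Let $z=z_D$. By (\ref{ibp}), $\beta^2\E[\alpha_t\Lambda_\tau\Theta]$ equals $0$ for $t\ge\tau$ and $(1-\lambda(t))\eta(t)$ for $t\in[t_0,\tau]$. So
\begin{equation}\label{z}
z=0\ \text{ on }[\tau,t_1],\qquad z=(1+\eps)\eta\ \text{ on }[0,\tau].
\end{equation}
For $f\in H_\tau$ define
\[
P(f)=2\E\Big[D\int_0^\tau f'\,dX\Big]-\bchi(\tau)\int_0^\tau f'^2\,dt+T^2\int(f^2-2\kappa tf)\,d\mu ,
\]
and let $P_0=C_\tau-\cQ_\tau(D)+2\dot h\,\E D$. Since $D+\kappa\alpha_*\perp V$, equations (\ref{S}) and (\ref{De}) give $S_\tau(\eta,V)=P_0+P(\eta)$.

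Now substitute $a=T^2(z-\kappa t)$ in (\ref{J}). By (\ref{marg}) the terms in $\kappa^2$ add up to
\[
\kappa^2\Big(\frac{\beta^2}2(1+q_1)^2-\int_0^{t_1}\bchi(t\vee\tau)\,dt-2T^2\int_0^{t_1}t\,m\,dt\Big)=C_\tau .
\]
Thus $J_\tau(D)=P_0+\int_0^\tau[2z'e'-\bchi(\tau)z'^2+2\kappa T^2mz]\,dt$. Since $\E[D\int_0^\tau z'\,dX]=\int_0^\tau z'(e'+ma)\,dt$, an integration by parts in $t$ turns this into $J_\tau(D)=P_0+P(z)$.

Finally, $D_\tau$ is $\chi_\tau\int_0^\tau\eta'\,dX$ plus a function of $X_\tau$. So (\ref{ibp}) gives
\[
\E\Big[D\int_0^\tau f'\,dX\Big]=\bchi(\tau)\int_0^\tau\eta'f'\,dt-\int fa\,d\mu,
\]
and $P(f)=\bchi(\tau)\int_0^\tau(2\eta'f'-f'^2)\,dt+T^2\int(f^2-2fz)\,d\mu$. Therefore
\[
S_\tau(\eta,V)-J_\tau(D)=\bchi(\tau)\int_0^\tau(z'-\eta')^2\,dt+T^2\int(z-\eta)^2\,d\mu .
\]
This tends to zero by (\ref{z}) and (\ref{small}).
\end{proof}

\paragraph{Proof of (i).}
By the two propositions $\Sigma_\tau(\delta)\to K_\tau(d)$, also when the parameters move. Given distinct $\theta_1,\theta_2\to\theta$, write them as $\theta'\pm\delta d'$ with $|d'|=1$, and pass to a subsequence along which $d'\to d$. Then $\Delta F/\delta^2$ is the difference of the unconstrained and the constrained $\Sigma$ at $\theta'$. It tends to $g_u(d)$, and $\theta_1-\theta_2=2\delta d'$. \qed

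\paragraph{Proof of (ii).}
Let $t_0\le\tau'<\tau<t_1$. We assume $K_{\tau'}(d)\le K_\tau(d)$ and prove that $d=0$.

For a constant $n$, read $\int_0^{t_0}n\,d\alpha$ as $n\alpha_{t_0}$. By (\ref{marg}) the orthogonal projection of $D_t$ on $\cA_{t_0}$ is $\beta^2\int_0^ta'\,d\alpha$, with squared norm $\beta^2\int_0^ta'^2$. Call the remainder $D_t^\perp$. From (\ref{J}) and (\ref{marg}),
\begin{equation}\label{mono}
J_{\tau'}(D)-J_\tau(D)=\int_{\tau'}^\tau m(t)\,\|D_t^\perp\|_2^2\,dt .
\end{equation}
Take the $D_\eps$ of Proposition \ref{nogap} at level $\tau$. We know that $J_{\tau'}(D_\eps)\le K_{\tau'}(d)$ and $J_\tau(D_\eps)\to K_\tau(d)$, so the right side of (\ref{mono}) tends to zero. The norm in it is nondecreasing in $t$, so it tends to zero for every $t<\tau$. Moreover $\eta_\eps$ converges in $H^1[0,t]$ for each $t<\tau$; call the limit $\eta$. By (\ref{z}),
\begin{equation}\label{limit}
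(D_\eps)_t\to\int_0^t(\eta'-\kappa)\,d\alpha\quad\text{in }L^2\qquad(t_0\le t<\tau).
\end{equation}

\emph{The function $\eta$ is linear.} Put $\hat\chi(t,x)=\E[\chi_\tau|X_t=x]$ and $\xi_t=\int_0^t\eta'\,dX$. By (\ref{De}) and the Markov property, $(D_\eps)_t-\hat\chi(t,X_t)\int_0^t\eta_\eps'\,dX$ is a function of $X_t$. Hence so is its limit
\[
\int_0^t(\eta'-\kappa)\,d\alpha-\hat\chi(t,X_t)\,\xi_t .
\]
This is an It\^o process with diffusion coefficient $(\eta'-\kappa)\chi_t-\eta'\hat\chi-\hat\chi_x\xi_t$. For $t_0<s<t<\tau$, its covariation with $X$ over $[s,t]$ is a function of the path on $[s,t]$. It follows that $\xi_s\int_s^t\hat\chi_x(r,X_r)\,dr$ is also such a function.

The function $\hat\chi(s,\cdot)$ is positive and vanishes at infinity, so for $t$ near $s$ the last integral is nonzero with positive probability. On that event $\xi_s$ is determined by the path after $s$. Under Wiener measure, which is equivalent to the law of $X$, the conditional law of $\xi_s$ given that path is Gaussian with variance $\int_0^s\eta'^2-\eta(s)^2/s$. This variance must vanish for all $s\in(t_0,\tau)$. So $\eta(t)=ct$ for a constant $c$.

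\emph{The constants $c$ and $\kappa$ vanish.} Let $U$ be a smooth compactly supported function of finitely many $X_t$ with $t\in[t_0,\tau)$. By (\ref{De}) and (\ref{ibp}), $\E[UD_\eps]=\E[U\tilde D_\eps]+\E[\chi_\tau\partial_{\eta_\eps}U]$. By (\ref{limit}),
\[
(c-\kappa)\E[U\alpha_\tau]=\E[U\tilde D]+\E[\chi_\tau\partial_\eta U].
\]
Apply (\ref{ibp}) to $\chi_\tau U$, with $\eta(t)=ct$ on all of $[0,\tau]$. As $U$ is arbitrary,
\begin{equation}\label{rigid}
(c-\kappa)\alpha_\tau=\tilde D_\tau+\chi_\tau\Theta_\eta-c\tau\zeta_\tau .
\end{equation}
By (\ref{EL}) and Lemma \ref{form}(c), $\tilde D=\sG(\dot h+\tilde V)$ for some $\tilde V\in\cA_{t_0}$. Divide (\ref{rigid}) by $\chi_\tau$. By Lemma \ref{form}(a),(b) and (\ref{tails}),
\[
(c-\kappa)\frac{\alpha_\tau}{\chi_\tau}-cX_\tau=\E[\tilde V|\cF_\tau]+\text{a bounded variable}.
\]
Write $\E[\tilde V|\cF_\tau]=\int_0^\tau n\,d\alpha$ and approximate $n$ in $L^2$ by step functions. The right side is then a bounded variable plus a stochastic integral whose quadratic variation is bounded by an arbitrarily small constant. Its square therefore has all exponential moments. The square of $X_\tau$ does not, because $X_\tau-B_\tau$ is bounded. Since $|\alpha_\tau|/\chi_\tau$ grows like $e^{2|X_\tau|}$, we conclude first that $c=\kappa$ and then that $c=0$.

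\emph{The constant $\dot h$ vanishes.} Now (\ref{rigid}) gives $\tilde D_\tau=0$. So $\E\tilde D=0$ and $\min\cE\ge0$. The constant $1$ is not in $\cA_{t_0}$, because $\alpha_{t_0}$ is either zero or nonconstant. Its component $D'$ orthogonal to $\cA_{t_0}$ is bounded, and satisfies $z_{D'}=0$ and $\E D'>0$. If $\dot h\ne0$, then $\cE(s\dot hD')<0$ for small $s>0$, a contradiction. Hence $d=0$. \qed

\section{Conclusions}

At fixed overlap inside the support of the Parisi measure, the free energy excess is of exact order $|\theta_1-\theta_2|^2$, and its coefficient is given by the one-copy problem (\ref{K}). No direction in the $(\beta,h)$ plane has a zero coefficient. This distinguishes the SK model from the generalized random energy model, which has no chaos along lines of constant magnetization \cite{FN}.

The variational estimate of \cite{FN} for a small field difference at fixed overlap is quadratic in $h_1-h_2$, and the theorem confirms this order. At $q_0=0$ that estimate is $2(h_1-h_2)^2u^2$. Formula (\ref{field}), with the near-critical approximation $x(q)\approx2q$, has the same form with prefactor $1/4$. The quadratic dependence on $T_1-T_2$ agrees with the prediction of \cite{RC}, and we obtain it at all temperatures and fields of the glass phase.

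We have not treated distant parameters or overlaps outside $(q_0,q_1)$. Nor have we treated the opposite order of limits, in which $u$ first approaches its typical value; the estimates of \cite{FN} proportional to $h_1|h_1-h_2|$ and to $(T_1-T_2)^4$ refer to that regime.

\appendix
\section*{Appendix}

We prove Proposition \ref{bounds}. Write $\beta_\pm=\beta(1\pm\kappa\delta)$, $T_\pm=1/\beta_\pm$ and $h_\pm=h\pm\delta\dot h$.

\subsection*{A. The upper bound}

Let $(y^+,y^-)$ be a centered Gaussian process on $[0,t_1]$ with independent increments, whose covariance matrix $\pi_{ab}(t)$ starts at $0$ and has continuous nondecreasing entries. Let $\tilde m:[0,t_1]\to[0,1]$ be nondecreasing. Denote by $\mathsf P_{\tilde m}$ the Parisi recursion, which applies $A\mapsto\tilde m^{-1}\log\E e^{\tilde mA}$ to the increments, backwards in time, and is extended from step functions $\tilde m$ by continuity. The Guerra--Talagrand interpolation \cite{G}, \cite[Section 15.7]{Tb} gives
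\begin{equation}\label{GT}
\begin{split}
F(\theta_+,\theta_-;u)\le{}&\mathsf P_{\tilde m}\Big[\sum_a\log2\cosh(h_a+y^a_{t_1})\Big]-\frac14\sum_{a,b}T_aT_b\int_0^{t_1}\tilde m\,d(\pi_{ab}^2)\\
&+\frac14\sum_{a,b}T_aT_b\big(\beta_a\beta_bR_{ab}-\pi_{ab}(t_1)\big)^2 ,
\end{split}
\end{equation}
where $R_{aa}=1$ and $R_{+-}=R_{-+}=u$. The last sum is the self-overlap term in the derivative of the interpolation, which is constant under the constraint. The other term of that derivative is minus a sum of squares.

Take a Lipschitz function $\eta$ on $[0,t_1]$ whose restriction to $[0,\tau]$ is in $H_\tau$, and whose restriction to $(\tau,t_1)$ has compact support. Put $V=-2\int_{(\tau,t_1)}\eta(t)\alpha_t\,d\mu$. Since $\mu$ has full support in $I$, the resulting pairs $(\eta,V)$ are dense in $H_\tau\times\cA_\tau$. As $S_\tau$ is continuous, it suffices to treat them.

Choose $dy^\pm=(1\pm2\delta\eta')^{1/2}\,dW^\pm$, where the Brownian motions $W^\pm$ coincide up to $\tau$ and have independent increments afterwards. Choose $\tilde m=m/2$ before $\tau$ and $\tilde m=m$ after. Then
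\[
\pi_{\pm\pm}=t\pm2\delta\eta,\qquad \pi_{+-}=t\wedge\tau-2\delta^2b(t\wedge\tau)+O(\delta^4),\qquad b(t)=\int_0^t\eta'^2 .
\]
At $\delta=0$ the right side of (\ref{GT}) is $2F(\theta)$. We compute its change.

\emph{The recursion after $\tau$.} The copies decouple. Up to a constant independent of $\delta$, they produce $\Phi^\pm(\tau,\cdot)$, where $\Phi^\pm$ solves the Parisi equation on $[\tau,t_1]$ with coefficient $m_\pm=m\circ\pi_{\pm\pm}^{-1}$ and agrees with $\Phi$ at $t_1$. For $f\in C^1$,
\begin{equation}\label{push}
\int_\tau^{t_1}f'\,(m_\pm-m)\,dt=-\int_{(\tau,t_1)}[f(t\pm2\delta\eta)-f(t)]\,d\mu .
\end{equation}
So $\nu=m_\pm-m$ has $L^1$ norm $O(\delta)$, and $\int\alpha_t\nu\,dt=\pm\delta V+o(\delta)$ in $L^2$.

Let $\Phi^s,X^s,\alpha^s$ correspond to $m+s\nu$, $0\le s\le1$, with $X^s_\tau=X_\tau$. The derivatives of $\Phi^s$ in $s$ solve linear parabolic equations with bounded coefficients. The Feynman--Kac formula gives $\partial_s^j\partial_x^k\Phi^s=O(\delta^j)$ for $j\ge1$, and
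\[
\partial_s\Phi^s(\tau,X_\tau)=\frac12\int_\tau^{t_1}\E[(\alpha^s_t)^2|X_\tau]\,\nu\,dt .
\]
The process $\dot\alpha_t=\partial_s\alpha_t^s|_{s=0}$ is a martingale, with $\dot\alpha_{t_1}=\chi_*\int_\tau^{t_1}(m\dot\alpha_t+\nu\alpha_t)\,dt$. This identity says that $\dot\alpha_{t_1}=\sG\int\alpha_t\nu\,dt$. Taylor's formula in $s$ and (\ref{marg}) now give
\begin{align*}
\E(\Phi^\pm-\Phi)(\tau,X_\tau)&=\frac{T^2}2\int_\tau^{t_1}t\,(m_\pm-m)\,dt+\frac{\delta^2}2\cQ_\tau^*(V)+o(\delta^2),\\
(\Phi^\pm_x-\Phi_x)(\tau,X_\tau)&=\pm\delta(\sG V)_\tau+o(\delta)\quad\text{in }L^2 .
\end{align*}
By (\ref{push}), $(\Phi^++\Phi^--2\Phi)(\tau,x)=O(\delta^2)$ uniformly in $x$, since $\E[\alpha_t^2|X_\tau=x]$ is $1$-Lipschitz in $t$.

\emph{The recursion before $\tau$.} We have $\mathsf P_{m/2}[A]=2\mathsf P_m[A/2]$. For a functional $\Xi$ of the path on $[0,\tau]$,
\[
\mathsf P_m[\Phi(\tau,\cdot)+\Xi]\le\Phi(0,h)+\log\E e^{\Xi(X)} .
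\]
For step functions $m\le1$ this is Jensen's inequality at each step, under the tilted law (\ref{dens}). The general case follows by approximation. We apply it to
\[
\Xi=\frac12\sum_\pm\Phi^\pm\Big(\tau,\,h_\pm+\int_0^\tau(1\pm2\delta\eta')^{1/2}\,dX\Big)-\Phi(\tau,X_\tau).
\]
With $\xi=\dot h+\int_0^\tau\eta'\,dX$, the argument of $\Phi^\pm$ is $X_\tau\pm\delta\xi-\frac12\delta^2\int_0^\tau\eta'^2\,dX+O(\delta^3)$. Each coefficient here is a Gaussian variable plus a bounded one. So $|\Xi|/\delta^2$ is bounded by a quadratic polynomial in Gaussians of bounded variance, and $\log\E e^\Xi=\E\Xi+O(\delta^4)$. By Lemma \ref{form}(a) and (\ref{marg}),
\begin{gather*}
\cQ_\tau^*(V)+2\E[\xi(\sG V)_\tau]+\E[\chi_\tau\xi^2]=\cQ^*_\tau(\xi+V),\\
\E\Big[\alpha_\tau\int_0^\tau\eta'^2\,dX\Big]=\int_0^\tau\eta'^2(\bchi+T^2tm)\,dt=\bchi(\tau)b(\tau)+T^2\int_0^\tau m\,d(tb).
\end{gather*}
Up to $o(\delta^2)$, the first term of (\ref{GT}) therefore increases by at most
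\[
\frac{T^2}2\sum_\pm\int_\tau^{t_1}t\,(m_\pm-m)\,dt+\delta^2\Big[\cQ^*_\tau(\xi+V)-\bchi(\tau)b(\tau)-T^2\int_0^\tau m\,d(tb)\Big].
\]

\emph{The other terms.} On $[0,\tau]$,
\[
\sum_{a,b}T_aT_b\pi_{ab}^2=4T^2t^2+8\delta^2T^2[(\eta-\kappa t)^2-tb]+O(\delta^4).
\]
The part of the second term of (\ref{GT}) after $\tau$ is $-\frac12\sum_\pm T_\pm^2\int_\tau^{t_1}t\,m_\pm\,dt$. Up to $o(\delta^2)$, the second term thus changes by
\[
-\frac{T^2}2\sum_\pm\int_\tau^{t_1}t\,(m_\pm-m)\,dt+\delta^2\Big[2\kappa\E[\alpha_*V]-3\kappa^2T^2\int_\tau^{t_1}t\,m\,dt-T^2\int_0^\tau m\,d\big((\eta-\kappa t)^2-tb\big)\Big].
\]
The third term changes by $\frac12\delta^2\kappa^2(\beta^2+3T^2t_1^2)+O(\delta^4)$. Add the three changes, and use
\[
\int t^2\,d\mu=t_1^2-2\int_0^{t_1}t\,m\,dt,\qquad -\int_0^\tau m\,d(\eta^2-2\kappa t\eta)=\int_{[0,\tau]}(\eta^2-2\kappa t\eta)\,d\mu .
\]
The total is $\delta^2S_\tau(\eta,V)+o(\delta^2)$.

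For $\tau=t_0$ we start from the sum of Guerra's bounds for the two separate copies. This is (\ref{GT}) without the terms $a\ne b$, since $m=0$ before $t_0$. The computation is unchanged. \qed

\subsection*{B. The lower bound}

We need one more property of the Parisi solution. Continue $X$ to all $t\ge t_1$ with drift $\tanh X$, and let $\Gamma(t)=\E\alpha_t^2$, where $\alpha_t=\tanh X_t$ for $t\ge t_1$.

\begin{lemma}\label{top}
There is $c>0$ such that $\Gamma(t_1+s)-T^2(t_1+s)\le-cs^2$ for $0\le s\le2\beta^2$.
\end{lemma}

\begin{proof}
By (\ref{marg}) it suffices to show that $\Gamma''(t_1+)<0$ and that $\Gamma(t)<T^2t$ for $t>t_1$. The latter is clear for $t\ge\beta^2$. By (\ref{ito}), $\Gamma''=\E[\zeta_t^2-2m\chi_t^3]$.

Let $h=0$ and $t\ge t_1$. By (\ref{dens}) and Pr\'ekopa's theorem, $X_t$ has density $r(x)\cosh x$ with $r$ even and log-concave. Then $\Gamma''=\int r\,(4\sech^3x-6\sech^5x)\,dx$. The bracket is negative for $|x|<x_0$ and positive for $|x|>x_0$, for some $x_0$, and its integral is $-\pi/4$. Hence $\Gamma''\le-\pi r(x_0)/4<0$, which gives both claims.

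Let $h\ne0$. Since $\Gamma''=0$ inside $I$, we have $\Gamma''(t_1+)=-2\mu(\{t_1\})\E\chi_*^3<0$. For the other claim we adapt the gap argument of \cite{Lh}. Put $n(t)=\Gamma(t)-t\Gamma'(t)$, so that $n(t_1)=0$, $n'=-t\Gamma''$ and $(\Gamma/t)'=-n/t^2$. On $(t_1,\beta^2)$, Theorem 2.3 of \cite{Lh} states that $n(t)\le0$ and $\Gamma''(t)=0$ together imply $\Gamma'''(t)>0$. So $n$ has no negative local minimum there, and once negative it stays negative.

Suppose $\Gamma(t)\ge T^2t$ for some $t\in(t_1,\beta^2)$. Since $\Gamma/t$ first decreases from $T^2$, the function $n$ is negative somewhere before $t$. Then $\Gamma/t$ increases on $[t,\beta^2]$, and $\Gamma(\beta^2)\ge1$. This is impossible.
\end{proof}

\emph{Step 1: message passing.} Let $\mathcal N_0,\mathcal N_1,\dots$ be independent separable infinite-dimensional Gaussian Hilbert spaces. Let $L_j=L^2(\sigma(\mathcal N_0,\dots,\mathcal N_j))$, and let $L$ be the closure of their union. Choose a linear isometry $\sW:L\to L$ which maps $L_0$ onto $\mathcal N_1$ and $L_j\ominus L_{j-1}$ onto $\mathcal N_{j+1}$. A related formalism appears in \cite{JP}.

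For $f_+,f_-\in L$ with values in $[-1,1]$, there are random $x^\pm\in[-1,1]^N$ such that, in probability, the joint empirical law of their coordinates tends to the law of $(f_+,f_-)$, and
\begin{equation}\label{amp}
H(x^\pm)/N\to\E[f_\pm\sW f_\pm].
\end{equation}
This restates the state evolution theorem \cite{JM,BMN}, \cite[Section 2]{Mo}. Write $H(x)=\frac12x\cdot Ax$ with $A$ symmetric. Let $y$ be a finite family in $\mathcal N_0$, and let $f_j=\varphi_j(y,\sW f_0,\dots,\sW f_{j-1})$ with $\varphi_j$ Lipschitz. Give each site an independent copy of $y$, and iterate
\[
x^j=\varphi_j(y,r^0,\dots,r^{j-1}),\qquad r^j=Ax^j-\sum_{i<j}\E[\partial_{r^i}\varphi_j]\,x^i .
\]
State evolution says that the empirical law of $(y,r^0,\dots,r^j)$ tends to the law of $(y,\sW f_0,\dots,\sW f_j)$ in the quadratic Wasserstein distance. Gaussian integration by parts then gives $x^j\cdot Ax^j/N\to2\E[f_j\sW f_j]$. By induction, variables of this form are dense in every $L_j$. Since $\|A\|\le3$ with probability tending to one, (\ref{amp}) follows by approximation and truncation to $[-1,1]$.

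\emph{Step 2: from magnetizations to spins.} For $f$ with values in $[-1,1]$ and $q=\E f^2$, let
\[
\TAP_\beta(f)=\inf_\omega\Big\{\E\inf_{y\in\mathbb R}\big(\Phi^\omega(\beta^2q,y)-fy\big)-\frac{\beta^2}2\int_q^1s\,\omega(s)\,ds\Big\}.
\]
Here $\omega$ runs over distribution functions on $[0,1]$, and $\Phi^\omega$ solves the Parisi equation with $m(t)=\omega(T^2t)$. This functional is continuous in the law of $f$ \cite{CPS}.

For $x\in[-1,1]^N$, let $B_n(x,\epsilon)$ be the set of $(\sigma^1,\dots,\sigma^n)$ for which all $\sigma^i\cdot x$ and all $\sigma^i\cdot\sigma^j$, $i\ne j$, are within $\epsilon N$ of $|x|^2$. Theorem 1 of \cite{CPS} concerns
\[
\frac1{nN}\log\sum_{B_n(x,\epsilon)}\exp\sum_i\beta\big(H(\sigma^i)-H(x)\big).
\]
It states that for small $\epsilon$ and large $n$ this is as close as we wish to $\TAP_\beta$ of the empirical law of $x$, for all $x$ at once, with probability tending to one. We deduce that
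\begin{equation}\label{pair}
F(\theta_+,\theta_-;\E f_+f_-)\ge\sum_\pm\Big(\beta_\pm\E[f_\pm\sW f_\pm]+h_\pm\E f_\pm+\TAP_{\beta_\pm}(f_\pm)\Big).
\end{equation}

Put $\epsilon_1=(4/n+3\epsilon)^{1/2}$. On $B_n(x,\epsilon)$, every signed average of the vectors $\sigma^i-x$ has norm at most $\epsilon_1\sqrt N$. So the average of $|(\sigma^i-x)\cdot x'|/N$ is at most $\epsilon_1$ for every $x'\in[-1,1]^N$. This controls the field term. For one $n$-tuple around $x^+$ and one around $x^-$, it also shows that the $n^2$ cross overlaps differ from $x^+\cdot x^-/N$ by at most $2\epsilon_1$ on average. Hence, for some cyclic matching of the two tuples, all but $\sqrt{\epsilon_1}\,n$ of the matched pairs differ by at most $2\sqrt{\epsilon_1}$.

Let $\cZ'$ be the partition function of the pairs in this window. The total Boltzmann weight of $B_n(x^+,\epsilon)\times B_n(x^-,\epsilon)$ is then at most
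\[
n2^n\,(\cZ')^{\,n(1-\sqrt{\epsilon_1})}\,\big(\cZ(\theta_+)\cZ(\theta_-)\big)^{n\sqrt{\epsilon_1}} .
\]
Letting $N\to\infty$ and then $\epsilon_1\to0$ proves (\ref{pair}).

\emph{Step 3: a lower bound on $\TAP$.} We use a martingale as a trial control, as in \cite{Mu}. In this step $\beta$ is arbitrary. Let $M_t=f+\int_\tau^tk\,dB$, $\tau\le t\le t_1$, take values in $(-1,1)$. Put $q'=\E M_{t_1}^2$, and let $\mathsf s(\cdot)$ be the entropy of a spin with a given mean. Let $dX'=\tanh X'\,ds+dB'$ start from $\operatorname{artanh}M_{t_1}$, with an independent Brownian motion $B'$, and put $\Psi(s)=\E\tanh^2X'_s-q'-T^2s$. Then
\begin{equation}\label{tap}
\TAP_\beta(f)\ge\beta\int_\tau^{t_1}\E[k_t]\,\|k_t\|_2\,dt+\E\,\mathsf s(M_{t_1})+\frac{\beta^2}4(1-q')^2-\frac12\max_{0\le r\le\beta^2}\int_0^r\Psi .
\end{equation}

To prove it, reparametrize $M$ by $s=\E M_t^2\in[q,q']$ and call the result $\hat M_s$. In this time $\int\|k_t\|_2\,dB_t$ is a Brownian motion $\hat B$ with $\hat B_q=0$. Continue to $s=1$ by $\hat M_s=\tanh X'_{\beta^2(s-q')}$, and continue $\hat B$ with the rescaled $B'$. The control formula of \cite{AC1} gives, conditionally on the initial data,
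\[
\Phi^\omega(\beta^2q,y)\ge\E\Big[\log2\cosh\Big(y+\beta^2\int_q^1\omega\hat M\,ds+\beta\hat B_1\Big)-\frac{\beta^2}2\int_q^1\omega\hat M^2\,ds\Big].
\]
Use $\log2\cosh y'\ge\mathsf s(\hat M_1)+\hat M_1y'$ and the martingale property. The expression minimized in $\TAP_\beta(f)$ is then at least
\[
\E\,\mathsf s(\hat M_1)+\beta\E[\hat M_1\hat B_1]+\frac{\beta^2}2\int_q^1\omega(s)\,(\E\hat M_s^2-s)\,ds .
\]
The interval $[q,q']$ contributes the first term of (\ref{tap}). If $\omega=1$ on $[q',1]$, the control is optimal there and both inequalities are equalities on that interval. The rest of the expression then equals the second and third terms of (\ref{tap}). In general $1-\omega$ is a mixture of indicators of intervals starting at $q'$, which gives the last term.

\emph{Step 4: the Parisi diffusion inside $L$.} For a grid $s_j=t_0+j\Delta$ we construct a Brownian motion $(B_t)_{t\in I}$, with values in $\bigoplus_j\mathcal N_j$, such that
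\begin{equation}\label{embed}
\|\sW\alpha_t-TB_t\|_2\le C\sqrt\Delta\qquad(t\in I).
\end{equation}
The construction is a version of those of \cite{Bo,Mo,Se}.

If $t_0>0$, put $\varphi(y)=\Phi_x(t_0,h+y)$. Take $G_0\in\mathcal N_0$ of variance $t_0$, and let $G_{j+1}=\beta\sW\varphi(G_j)$. By (\ref{marg}) all $G_j$ have variance $t_0$. For $k>j$ the correlation of $G_j$ and $G_k$ is the $j$th iterate at $0$ of $r\mapsto\beta^2\E[\varphi(G)\varphi(G')]/t_0$, where $G,G'$ have variance $t_0$ and correlation $r$. This map is a nonlinear power series with nonnegative coefficients. By (\ref{marg}) its value and slope at $1$ are both $1$. So the iterates tend to $1$ and $G_j$ converges in $L^2$. Its limit $B_{t_0}$ satisfies $B_{t_0}=\beta\sW\alpha_{t_0}$. If $t_0=0$, both sides are zero.

Take the first increment $B_{s_1}-B_{s_0}$, and the Brownian bridges between grid points, from $\mathcal N_0$. Then set
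\[
B_{s_{j+2}}-B_{s_{j+1}}=\beta\sW(\alpha_{s_{j+1}}-\alpha_{s_j}).
\]
This Gaussian variable has variance $\Delta$ by (\ref{marg}). It is independent of the path up to $s_{j+1}$, because martingale increments are orthogonal and the range of $\sW$ is orthogonal to $\mathcal N_0$. Summing over $j$ gives (\ref{embed}).

\emph{Step 5: the perturbation.} Since $J_\tau$ is continuous on $\cH$, we may assume that $D$ is a smooth compactly supported function of the values of $B$ at finitely many interior points of $I$. Then $w_t$ is bounded. Let $\rho=\|D_\tau^\perp\|_2^2$, with $D_\tau^\perp$ as in (\ref{mono}). Fix an integer $n$, put $c_j=1-j/n$ for $0\le j\le n$, and define in $L$
\[
\gamma_0=\sW D_\tau^\perp,\qquad \gamma_{j+1}=\sW(\beta\chi_\tau\gamma_j),\qquad \gamma=\sum_{j=0}^{n-1}c_{j+1}\gamma_j,\qquad v=D_\tau+\beta\chi_\tau\gamma .
\]
As $\Delta\to0$, the $\gamma_j$ become independent centered Gaussians of variance $\rho$, independent of $\cF_\tau$. Indeed, they are jointly Gaussian with $B$, so it suffices to check covariances. By (\ref{embed}), $\E[\gamma_0B_t]\to\beta\E[D_\tau^\perp\alpha_t]=0$. Suppose the claim holds up to $j$. The covariances of $\gamma_{j+1}$ with $B_t$, $\gamma_0$ and $\gamma_{i+1}$ ($t\le\tau$, $i\le j$) are
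\[
\beta^2\E[\chi_\tau\gamma_j\alpha_t]+o(1),\qquad \beta\E[\chi_\tau\gamma_jD_\tau^\perp],\qquad \beta^2\E[\chi_\tau^2\gamma_i\gamma_j].
\]
They tend to $0$, $0$ and $\rho\,\mathbf 1_{i=j}$, the last because $\beta^2\E\chi_\tau^2=1$. Also, up to errors tending to zero in $L^2$,
\[
\sW\alpha_\tau=TB_\tau,\qquad \sW v=\beta\int_0^\tau a'\,dB+\sum_{j=0}^nc_j\gamma_j .
\]
Hence $\E[(\alpha_\tau\pm\delta v)\sW(\alpha_\tau\pm\delta v)]$ tends to
\begin{equation}\label{en1}
\int_0^\tau\big[T\bchi\pm\delta(Te'+\beta\bchi a')+\delta^2\beta a'e'\big]\,dt+\delta^2\beta\bchi(\tau)\rho\sum_{j<n}c_jc_{j+1}.
\end{equation}

We now work with the limiting law, in which $\gamma$ is independent of $B$ and is known at time $\tau$. Put $\hat D=D+\beta\gamma\Lambda_\tau$. Then $\hat D_\tau=v$, and $\hat D$ has the same $a$, $e$ and mean as $D$. Write $d\hat D_t=\hat w_t\,dB_t$. Let $M^\pm_{t_1}=\alpha_*\pm[\delta\hat D]$, where the bracket denotes truncation to $[-\chi_*/4,\chi_*/4]$. Then $1-|M^\pm_{t_1}|\ge(1-|\alpha_*|)/2$. Since $\hat D/\chi_*$ has all moments, the effect of the truncation is smaller than any power of $\delta$.

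Let $M_t^\pm$ be the associated martingales and $f_\pm=M_\tau^\pm$. These are bounded functions of $B|_{[t_0,\tau]}$ and $\gamma$, Lipschitz in $\gamma$. We apply (\ref{pair}) to the same functions in $L$, let $\Delta\to0$, and use (\ref{tap}).

The last term of (\ref{tap}) is $O(|\delta|^3)$. Indeed $\Psi(0)=0$ and $\Psi'(s)=\E\sech^4X_s'-T_\pm^2$, and the starting point of $X'$ differs from $X_{t_1}$ by $O(\delta)$ in $L^1$. Lemma \ref{top} then gives $\Psi(s)\le C|\delta|s-cs^2$.

Apart from the truncation, $k_t=\chi_t\pm\delta\hat w_t$, and $\|\chi_t\|_2=T$. Up to $O(|\delta|^3)$,
\begin{align}
\int_\tau^{t_1}\E[k_t]\|k_t\|_2\,dt&=\int_\tau^{t_1}\Big[T\bchi\pm\delta(Te'+\beta\bchi a')+\delta^2\beta a'e'+\frac{\delta^2\beta}2\bchi\,(\E\hat w_t^2-\beta^2a'^2)\Big]dt,\label{en2}\\
\E\,\mathsf s(M^\pm_{t_1})&=\E\,\mathsf s(\alpha_*)\mp\delta\E[X_{t_1}\hat D]-\frac{\delta^2}2\E\frac{\hat D^2}{\chi_*},\nonumber\\
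1-q'&=\bchi(t_1)\mp2\delta a(t_1)-\delta^2\E\hat D^2 .\nonumber
\end{align}
Insert these expansions and (\ref{en1}) in (\ref{pair}) and (\ref{tap}). At order zero each copy gives
\[
\int_0^{t_1}\bchi\,dt+h\E\alpha_*+\E\,\mathsf s(\alpha_*)+\frac{\beta^2}4(1-q_1)^2=F(\theta).
\]
The equality follows from $\mathsf s(\alpha_*)=\log2\cosh X_{t_1}-\alpha_*X_{t_1}$, It\^o's formula and (\ref{parisi}). The first order terms cancel between the two copies.

For the second order we use the following consequences of (\ref{marg}) and Lemma \ref{form}(a):
\begin{gather*}
\beta^2\int_\tau^{t_1}\bchi\,\E\hat w_t^2\,dt-\beta^2\bchi(t_1)\E\hat D^2-\E\frac{\hat D^2}{\chi_*}=-\cQ_\tau(\hat D)-\beta^2\bchi(\tau)\E v^2,\\
\cQ_\tau(\hat D)=\cQ_\tau(D)+\beta^2\bchi(\tau)\rho\sum_{j\ge1}c_j^2,\qquad
\E v^2=\beta^2\int_0^\tau a'^2\,dt+\rho\sum_{j\ge0}c_j^2,\\
\beta^2\int_0^{t_1}\bchi a'\,dt-\beta^2\bchi(t_1)a(t_1)=\int_0^{t_1}ma\,dt .
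\end{gather*}
The coefficient of $\delta^2$, summed over the two copies, is then
\[
J_\tau(D)-\beta^2\bchi(\tau)\rho\sum_{j<n}(c_j-c_{j+1})^2=J_\tau(D)-\frac{\beta^2\bchi(\tau)\rho}n .
\]

It remains to fix the overlap. All the errors above are uniform in $\tau$. The overlap $\E f_+f_-$ is continuous in $\tau$ and equals $T^2\tau+O(\delta^2)$. For $\tau>t_0$ we therefore obtain the prescribed overlap exactly by making the construction at a level $\tau+O(\delta^2)$. This changes $J_\tau(D)$ by $o(1)$. For $\tau=t_0$ nothing needs adjusting, because $F(\theta_+)+F(\theta_-)$ bounds the left side of (\ref{pair}). Letting $\delta\to0$ and then $n\to\infty$ proves the lower bound. \qed

\subsection*{C. Moving parameters}

Let $(\theta',\tau',d')\to(\theta,\tau,d)$ as $\delta\to0$. In the unconstrained case $\tau'$ is the lower endpoint of the support at $\theta'$. The Parisi measures converge weakly. Hence the spatial derivatives of $\Phi$ converge uniformly, and so do the diffusions driven by a common $B$ \cite{AC1,AC2}.

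The equation $\Gamma(t)=T^2t$ has no solution outside $I$. On the right this is Lemma \ref{top}. On the left, $\Gamma$ is strictly convex on $[0,t_0]$ and tangent to $T^2t$ at $t_0$. Together with weak convergence, this shows that the endpoints of the support converge. The functions $s\mapsto\Gamma(t_1+s)$ then converge in $C^2$, so Lemma \ref{top} holds near $\theta$ with a single constant. All other constants in parts A and B depend only on bounds for $\beta$, $T$, $h$, $d$ and the trial functions. It remains to choose trial functions at $\theta'$ for which the coefficients of $\delta^2$ converge.

In part A use $\eta(t\tau/\tau')$ in the constrained case, and $\eta$ itself in the unconstrained case. Linearity on $[0,t_0]$ played no role in that computation. The variables $\xi$ and $V$ converge in $L^2$, because $\eta$ is Lipschitz and the measures converge weakly. Differentiating $\cQ_\tau^*(V)$ in $\tau$ and using Lemma \ref{form}(a) gives
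\[
\cQ_\tau^*(V)=\E[\chi_*V^2]+\int_\tau^{t_1}m(t)\,\E\big[\E[\Lambda_tV|\cF_t]^2\big]\,dt .
\]
This formula and $(\sG V)_\tau=\E[\Lambda_\tau V|\cF_\tau]$ show that the coefficient converges to $S_\tau(\eta,V)$.

In part B use the same function $D$ of finitely many values of $B$. Its times lie inside the support for $\theta'$ near $\theta$. The functions $a'$ and $e'$ converge almost everywhere, and they are uniformly bounded. Boundedness needs comment only on $[0,t_0]$ when $t_0$ tends to zero. There $|e(t_0)|\le Ct_0$ and $|a(t_0)|\le C(|\alpha_0|+t_0)$. Tangency at $t_0$ and the boundedness of $\Gamma''$ give $\alpha_0^2=\Gamma(0)\le Ct_0^2$, so both slopes are bounded. By dominated convergence the value of (\ref{J}) at $\theta'$ tends to $J_\tau(D)$. This completes the proof of Proposition \ref{bounds}. \qed

\begin{thebibliography}{99}\small
\bibitem{K} I. Kondor, J. Phys. A 22 (1989) L163.
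\bibitem{KV} I. Kondor and A. V\'egs\H{o}, J. Phys. A 26 (1993) L641.
\bibitem{FN} S. Franz and M. Ney-Nifle, On chaos in mean field spin glasses, arXiv:cond-mat/9412083.
\bibitem{R} T. Rizzo, Against chaos in temperature in mean-field spin-glass models, arXiv:cond-mat/0103375.
\bibitem{RC} T. Rizzo and A. Crisanti, Chaos in temperature in the Sherrington--Kirkpatrick model, Phys. Rev. Lett. 90 (2003) 137201.
\bibitem{PR} G. Parisi and T. Rizzo, Chaos in temperature in diluted mean-field spin-glasses, arXiv:1002.1369.
\bibitem{CP} W.-K. Chen and D. Panchenko, An approach to chaos in some mixed $p$-spin models, arXiv:1201.2198.
\bibitem{C} W.-K. Chen, Chaos in the mixed even-spin models, arXiv:1211.7354.
\bibitem{P16} D. Panchenko, Chaos in temperature in generic $2p$-spin models, arXiv:1502.03801.
\bibitem{AL} P. M. Aronow and P. Lopatto, Overlap structure of mixed even $p$-spin models, arXiv:2609.17442.
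\bibitem{CPS} W.-K. Chen, D. Panchenko and E. Subag, The generalized TAP free energy, arXiv:1812.05066.
\bibitem{Su} E. Subag, Following the ground states of full-RSB spherical spin glasses, Comm. Pure Appl. Math. 74 (2021) 1021.
\bibitem{Mo} A. Montanari, Optimization of the Sherrington--Kirkpatrick Hamiltonian, FOCS 2019.
\bibitem{Se} M. Sellke, Optimizing mean field spin glasses with external field, Electron. J. Probab. 29 (2024).
\bibitem{L0} P. Lopatto, Full replica symmetry breaking in the Sherrington--Kirkpatrick model, arXiv:2607.11756.
\bibitem{Lh} P. Lopatto, Parisi measure of the Sherrington--Kirkpatrick model with external field, arXiv:2610.00127.
\bibitem{P18} D. Panchenko, Free energy in the mixed $p$-spin models with vector spins, Ann. Probab. 46 (2018) 865.
\bibitem{G} F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, Comm. Math. Phys. 233 (2003) 1.
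\bibitem{T06} M. Talagrand, The Parisi formula, Ann. of Math. 163 (2006) 221.
\bibitem{AC1} A. Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, Comm. Math. Phys. 335 (2015) 1429.
\bibitem{To} F. L. Toninelli, About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model, Europhys. Lett. 60 (2002) 764.
\bibitem{LAT} P. Lopatto, Replica symmetry up to the de Almeida--Thouless line in the Sherrington--Kirkpatrick model, arXiv:2604.11921.
\bibitem{AC2} A. Auffinger and W.-K. Chen, On properties of Parisi measures, Probab. Theory Related Fields 161 (2015) 817.
\bibitem{Tb} M. Talagrand, \emph{Mean Field Models for Spin Glasses}, Vol. II, Springer, 2011.
\bibitem{JP} C. Jones and L. Pesenti, Fourier analysis of iterative algorithms, arXiv:2404.07881.
\bibitem{JM} A. Javanmard and A. Montanari, State evolution for general approximate message passing algorithms, with applications to spatial coupling, Inf. Inference 2 (2013) 115.
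\bibitem{BMN} R. Berthier, A. Montanari and P.-M. Nguyen, State evolution for approximate message passing with non-separable functions, Inf. Inference 9 (2020) 33.
\bibitem{Mu} J.-C. Mourrat, Un-inverting the Parisi formula, arXiv:2308.10715.
\bibitem{Bo} E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model, Comm. Math. Phys. 325 (2014) 333.
\end{thebibliography}

\end{document}
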